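# A Constant-Factor Approximation for Maximum Weight Independent Set of Rectangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 94-approximation algorithm for finding a maximum-weight set of pairwise disjoint rectangles among $n$ axis-parallel rectangles with arbitrary positive weights. The best previous polynomial-time ratio was $O(\log\log n)$.

## 1. Introduction

In *Maximum Weight Independent Set of Rectangles* (MWISR), we are given $n$ axis-parallel rectangles with weights $w(R)>0$. We seek a *packing*, that is, a subfamily of pairwise disjoint rectangles, of maximum weight $\mathrm{OPT}$.

**Previous results.** Chan and Har-Peled [6] gave an $O(\log n/\log\log n)$-approximation. Chalermsook and Walczak [5] improved the ratio to $O(\log\log n)$, the best previously known in polynomial time. Adamaszek and Wiese [2] gave a quasi-polynomial-time approximation scheme.

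For unit weights, Mitchell [13] obtained the first constant ratio, and Gálvez, Khan, Mari, Mömke, Pittu and Wiese [11] improved it to $2+\varepsilon$. Very recently, Gajjala, Raman and Ray [10] gave a simpler $(2+\varepsilon)$-approximation, which also covers weights whose largest-to-smallest ratio is bounded by a constant. Whether a constant ratio is achievable for arbitrary weights has remained open; see, for example, [8]. We show that it is.

**Theorem 1.** *MWISR has a deterministic polynomial-time 94-approximation algorithm.*

We have not optimized the ratio or the running time.

**Approach.** Our argument loosely parallels the proof by de Berg, Kar, Khan and Kundu [3] that disjoint fat convex objects have a guillotine-separable subfamily of linear size. That proof has two components. One is a random hierarchical grid that each object survives with constant probability, however many scales there are. The other is a recursion controlled by a *local packing bound*: each cut meets few objects. Their versions of these components do not apply to arbitrary rectangles, but two parts of our argument play similar roles.

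1. **A local packing bound (Sections 3–5).** We partition the plane recursively and keep only the $O(\log n)$ heaviest rectangles of the optimum on each cut. A constant fraction of the discarded weight is guillotine-separable, up to a small error. A constant fraction of the kept weight has a recursive decomposition with $O(\log n)$ simple regions per step.
2. **A random hierarchical rounding (Sections 6–7).** We round every step of this decomposition to a grid of polylogarithmic size that the algorithm can enumerate. Each side of a rectangle is at risk in only one step, so the losses do not compound with depth.

Each step then asks for the best $O(\log n)$ disjoint regions among $\operatorname{polylog} n$ candidates. A theorem of Marx and Pilipczuk [12] solves this exactly in polynomial time.

**Further credit.** Section 3 uses the classical binary space partition technique of [9, 14]. Section 4 is a weighted relative of the arguments for long rows in [10, Lemmas 3 and 5]. That paper also combines guillotine cuts with subproblems of polylogarithmic size. Colouring away conflicts in a cutting hierarchy goes back to [1]. Rounding to coarse grids was used for unit weights in [4, 7].

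## 2. Preliminaries

**Weights.** Replace each weight $w$ by $\lfloor 1000n\,w/w_{\max}\rfloor$ and discard rectangles of weight zero. In the original units, every packing loses at most $w_{\max}/1000\le \mathrm{OPT}/1000$. From now on, $w$ and $\mathrm{OPT}$ refer to these polynomially bounded integer weights.

**Coordinates.** Replace the side coordinates on each axis by their ranks. At ties, rank starts before ends if the rectangles are closed, and ends before starts if they are open. This preserves the intersection graph. Let $N=2^\ell$ be the least power of two exceeding $2n$. All input rectangles now lie in the interior of $\Omega=[0,N]^2$, and their side coordinates on each axis are distinct integers.

A *pixel* is a unit square of $\Omega$ with integer corners. A *box* is an axis-parallel rectangle in $\Omega$ with integer corners. For inclusion, difference and disjointness, we identify a box with its set of pixels. Boxes are nonempty unless stated otherwise, and two boxes *overlap* if they share a pixel. A set of pixels is *connected* if it is connected under adjacency along sides. A line or segment *crosses* a box if it contains an interior point of the box.

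**Separable families.** A family of disjoint boxes is *separable* if it has at most one member, or if an axis-parallel line crossing no member splits it into two nonempty separable families. Such lines can be taken at integer coordinates. Subfamilies of separable families are separable.

Given nonnegative values on all boxes and a set $U$ of pixels, we can find a separable family of boxes inside $U$ of maximum total value in polynomial time. Indeed, the optimum inside a box $Q$ is obtained by taking nothing, by taking $Q$ itself if $Q\subseteq U$, or by splitting $Q$ into two boxes and adding their optima.

**Packing connected sets.** We use the following published result.

**Theorem 2** (Marx and Pilipczuk [12, Theorem 1.3 of the arXiv version]). *Let $G$ be a planar graph, $\mathcal D$ a family of connected vertex sets, $C\subseteq V(G)$, and $s$ a positive integer. In time $|\mathcal D|^{O(\sqrt s)}|V(G)|^{O(1)}$ one can find at most $s$ pairwise disjoint members of $\mathcal D$ whose union contains as many vertices of $C$ as possible.*

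**Corollary 3.** *Let $\mathcal D$ be a family of connected pixel sets with nonnegative integer values bounded by $n^{O(1)}$. A maximum-value collection of at most $s$ disjoint members can be found in time $|\mathcal D|^{O(\sqrt s)}n^{O(1)}$.*

*Proof.* Start with the planar adjacency graph of the pixels. For each $U\in\mathcal D$ of value $g$, attach $g$ new pendant vertices to one pixel of $U$, and add them to $U$ only. Apply Theorem 2 with $C$ the set of all new vertices. ∎

**Hierarchies.** A *$k$-hierarchy* for a packing $P$ is a rooted tree with a box $Q_v$ at each node $v$, such that:

- **(H1)** The boxes of the children of $v$ are disjoint and lie in $Q_v$.
- **(H2)** These boxes are divided into at most $k$ groups, each of which is separable. Group $j$ lies in a set $A_j\setminus B_j$, where $B_j\subseteq A_j\subseteq Q_v$ are boxes and $B_j$ may be empty. The sets $A_j\setminus B_j$ are pairwise disjoint.
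- **(H3)** The members of $P$ are assigned to distinct leaves, and each lies in the box of its leaf.

We call $A_j,B_j$ the *auxiliary boxes* of $v$.

**Parameters.** Throughout,
$$K=10^6\ell,\qquad k=9K,\qquad q=10^6k(2\ell+1)(\ell+1).$$
Fix an optimal packing $P$. The constructions in Sections 3–5 and 7, including all random choices, are used only in the analysis.

## 3. A cutting tree

A *cutting tree* is a binary tree with a box, called its *cell*, at each node. The root cell is $\Omega$. The cell of an internal node is split into the cells of its children by an axis-parallel segment, its *cut*. We regard cuts as open segments and identify each internal node with its cut. The depth is at most $2N$, since width plus height decreases at each step.

For $R\in P$, consider the lowest node whose cell contains $R$. If it is a leaf, $R$ is *uncut*. Otherwise its cut crosses $R$ and is called the *first cut* $e(R)$. Every other cut crossing $R$ is a descendant of $e(R)$.

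**Lemma 4.** *There is a cutting tree $T$ with the following properties.*

*(a) Every leaf cell lies inside a member of $P$ or overlaps none.*

*(b) If $R\in P$ has a first cut, then $R$ is crossed by no other cut parallel to $e(R)$, and by at most two cuts perpendicular to $e(R)$. In particular, $R$ overlaps at most four leaf cells.*

*Proof.* An *edge* is a side of a member of $P$ without its endpoints. Edges are pairwise disjoint and cross no member of $P$. An edge is *active* in a cell if it meets the cell's interior. An active edge *traverses* the cell if it splits the cell's interior in two. An active edge is *anchored* at a side of the cell if it meets that side. A side is *clean* if no edge is anchored at it.

We maintain the invariant that every cell has a traversing edge or a clean side. This holds for $\Omega$. A cell with no active edge is a leaf, which gives (a). Any other cell is cut as follows.

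1. If an edge traverses the cell, cut along it. The new side of each child is clean.
2. Otherwise, choose a clean side, and suppose by symmetry that it is the top.
   - If some edges are anchored at the bottom, cut horizontally through the highest of their upper endpoints. This point is below the top because no edge traverses the cell. The upper child has a clean top, and the lower child has a traversing edge.
   - If the bottom is also clean, cut horizontally at any integer height strictly inside the cell. Such a height exists, since an active edge in a cell of height one would traverse it. Both children have a clean side.

By construction, no cut meets a perpendicular edge that is anchored in its cell.

*Each edge is met by at most one perpendicular cut.* Suppose two such cuts $e,f$ exist. If $e$ is an ancestor of $f$, then the edge has points both inside and outside the interior of the cell of $f$. It is therefore anchored there, a contradiction. If neither is an ancestor of the other, their lowest common ancestor is also a perpendicular cut meeting the edge, and the previous case applies.

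*Every cut crossing $R\in P$ meets a perpendicular edge of $R$.* Such a cut comes from rule 2. Suppose it is vertical, with cell $C$. If it meets neither horizontal edge of $R$, then the $y$-range of $R$ contains that of $C$. Hence either a vertical edge of $R$ traverses $C$, or $C\subseteq R$ and $C$ has no active edge. Both are impossible under rule 2.

Now suppose $e(R)$ is vertical. Each horizontal edge of $R$ is met by $e(R)$ or lies on the boundary of its cell. In either case, no later vertical cut meets that edge. So no other vertical cut crosses $R$. The two vertical edges of $R$ allow at most two horizontal cuts. The case of a horizontal first cut is symmetric. ∎

Fix this tree $T$. For each cut $e$, call the $K$ heaviest members of $P$ with first cut $e$ *leading*. Break ties arbitrarily, and take all of them if there are fewer than $K$. Uncut members are also leading. The remaining members are *surplus*. Write
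$$P=P^{\rm lead}\cup P^{\rm ver}\cup P^{\rm hor},$$
where the surplus members are divided according to the direction of their first cut.

## 4. The surplus rectangles

**Lemma 5.** *$P^{\rm ver}$ has a separable subfamily of weight at least*
$$\frac4{27}\,w(P^{\rm ver})-\frac{54\ell}{K}\,\mathrm{OPT}.$$
*The same holds for $P^{\rm hor}$.*

*Proof.* By symmetry we treat $P^{\rm ver}$. In this proof, "cut" means a vertical cut of $T$. Let $c(e)$ be the largest weight of a surplus rectangle with first cut $e$, or $0$ if there is none. If $c(e)>0$, then $e$ has $K$ leading rectangles of weight at least $c(e)$. Hence
$$\sum_e c(e)\le \mathrm{OPT}/K. \tag{1}$$

**Guards.** For $R\in P^{\rm ver}$, let $y_R$ be the height of its bottom side plus $1/2$. Consider the cuts $g$ that meet the line $y=y_R$ and satisfy $c(g)\ge w(R)/2$. The *right guard* of $R$ is a leftmost such cut lying at or to the right of the right side of $R$. If there is none, the right guard is the right side of $\Omega$. Define the *left guard* symmetrically.

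Any such cut lying strictly between the two guards crosses $R$. Lemma 4(b) therefore gives:

> $(*)$ If a cut $g$ with $c(g)\ge w(R)/2$ meets the line $y=y_R$ strictly between the guards of $R$, then $g=e(R)$.

Switch each cut *on* independently with probability $1/3$, and *off* otherwise. The sides of $\Omega$ count as off. Keep $R$ if $e(R)$ is on and both its guards are off. This has probability at least $\frac13(\frac23)^2=\frac4{27}$. Fix an outcome for which the kept family $F$ has weight at least $\frac4{27}w(P^{\rm ver})$.

By Lemma 4(b), no off cut crosses a member of $F$. In particular, no guard of a member of $F$ crosses any member of $F$.

**Selection.** We process the dyadic intervals $J\subseteq[0,N]$ of lengths $N,N/2,\dots,1$, in this order. Each receives a family $F_J\subseteq F$ lying in the slab $[0,N]\times J$. We start with $F_{[0,N]}=F$. If $J$ has length one, we *save* all of $F_J$.

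Suppose $J$ is longer. A vertical segment *spans* $J$ if its $y$-range contains the interior of $J$. Call $R\in F_J$ *enclosed* if $e(R)$ and both guards of $R$ span $J$. A *component* of $F_J$ is a connected component of the intersection graph of the open $x$-projections of its members.

We claim that enclosed members $R,R'$ of the same component have the same first cut. Assume $w(R)\ge w(R')$. The guards of $R'$ span $J$ and cross no member of $F_J$, so the whole component lies between them. Thus $e(R)$ lies strictly between them. It spans $J$, and $c(e(R))\ge w(R')$. Applying $(*)$ to $R'$ gives $e(R)=e(R')$.

Consequently, the enclosed members of a component have pairwise disjoint open $y$-projections. In each component, do the following.

- If the horizontal midline of the slab crosses an enclosed member $R$, *save* $R$. *Delete* all other members of the component crossed by the midline or by the lines through the top and bottom of $R$.
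- Otherwise, delete all members of the component crossed by the midline.

Pass each member that was neither saved nor deleted to the half of $J$ whose slab contains it. Note that no enclosed member is deleted.

**The saved rectangles are separable.** We show, by induction on the length of $J$, that the eventually saved members of $F_J$ are separable. For length one, vertical lines suffice.

For longer $J$, first separate the components by vertical lines. If a rectangle $R$ was saved at $J$ in a component, split that component along the top and bottom of $R$. In the strip between these two lines, split off $R$ along its vertical sides. None of these lines crosses a saved member of the part being split. Finally, split every remaining part along the midline. Each resulting family is separable by induction.

**The deleted weight.** A rectangle $R$ deleted at $J$ is not enclosed. Charge its weight to $e(R)$ if $e(R)$ does not span $J$. Otherwise, charge it to one of its guards that does not span $J$. That guard is a cut, since the sides of $\Omega$ span $J$.

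In both cases, the charged cut meets the line $y=y_R$ but does not span $J$. So it has an endpoint whose height lies in the interior of $J$. Each cut is therefore charged at no more than two intervals of each length, and at no more than $2\ell$ intervals in total.

Fix a cut $g$ and an interval $J$. Members of $F_J$ with a common first cut lie in one component, and a horizontal line crosses at most one of them. Hence at most three of them are deleted at $J$. Thus $g$ receives at most $3c(g)$ as a first cut.

The rectangles charged to $g$ as their right guard have weight at most $2c(g)$. Divide them into the weight classes $(2^{-i}c(g),\,2^{1-i}c(g)]$ for $i\ge0$. Let $R,R'$ be in one class. By the charging rule, both first cuts span $J$. Assume that $e(R)$ is not to the left of $e(R')$. Since $e(R)$ is strictly to the left of $g$, it lies strictly between the guards of $R'$. Also $c(e(R))\ge w(R)\ge w(R')/2$. By $(*)$, $e(R)=e(R')$.

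So each class has at most three members, and $g$ receives at most $3\sum_{i\ge0}2^{1-i}c(g)=12c(g)$ as a right guard. The same bound holds as a left guard.

The total deleted weight is thus at most $2\ell\cdot27\sum_g c(g)$. Now apply (1). ∎

## 5. The leading rectangles

**Lemma 6.** *Some $P'\subseteq P^{\rm lead}$ with $w(P')\ge w(P^{\rm lead})/5$ has a $k$-hierarchy with root box $\Omega$ and height at most $2N$.*

*Proof.* Write $C_v$ for the cell of a node $v$ of $T$. Each side of $C_v$ lies on the boundary of $\Omega$ or along the cut of a proper ancestor. We say that these at most four cuts *bound* $v$. Working from the root down, colour the cuts with five colours so that each differs from all cuts bounding it.

We need the following observation.

> $(**)$ If $f$ is a proper descendant of $e(R)$ and $C_f$ overlaps $R$, then $e(R)$ bounds $f$.

Indeed, suppose that $e(R)$ is vertical and $C_f$ is to its right. Since $R$ extends to the left of $e(R)$, the left side of $C_f$ crosses $R$. By Lemma 4(b), the vertical cut along that side is $e(R)$. The other cases are symmetric.

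Let $P'$ consist of the uncut rectangles and the leading rectangles whose first cut has a chosen colour, called red. For the best choice of colour, $w(P')\ge w(P^{\rm lead})/5$.

Call a node $v$ *clear* if every member of $P'$ overlapping $C_v$ lies in $C_v$. The root is clear. For each clear $v$, we build by induction a $k$-hierarchy for the members of $P'$ in $C_v$. Its root box will be $C_v$, and its height will be at most the height of $v$ in $T$.

If $v$ is a leaf, then $C_v$ contains at most one member, and a single node suffices. Otherwise, let $S$ be the set of members of $P'$ with first cut $v$. Then $|S|\le K$. If $S$ is empty, both children of $v$ are clear. We attach their hierarchies as a single group, with $A_1=C_v$ and $B_1=\emptyset$.

Suppose $S\ne\emptyset$, so that $v$ is red. *Mark* the nodes in the subtree of $v$ whose cells overlap a member of $S$. A *frontier node* is an unmarked node with a marked parent. The frontier cells are disjoint from each other and from all members of $S$.

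We claim that every $R\in P'\setminus S$ inside $C_v$ lies in a frontier cell. Otherwise, the lowest node $f$ whose cell contains $R$ is marked. It cannot be a leaf, because by Lemma 4(a) a marked leaf cell lies inside a member of $S$. So $f=e(R)$ is red, and $f\ne v$. By $(**)$, applied to a member of $S$, the cut $v$ bounds $f$. This contradicts the colouring and proves the claim. In particular, all frontier nodes are clear.

Below the root box $C_v$, attach the hierarchies of the frontier nodes, and one leaf with box $R$ for each $R\in S$. It remains to form the groups for (H2). Each $R\in S$ is its own group, with auxiliary boxes $R$ and $\emptyset$.

The marked nodes form a tree whose leaves are leaves of $T$. By Lemma 4(b), it has at most $4K$ leaves, and hence fewer than $4K$ nodes with two marked children. It therefore splits into fewer than $8K$ disjoint downward paths $u_0,\dots,u_r$, where $u_r$ has zero or two marked children and each earlier node has exactly one.

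For such a path with $r\ge1$, the cells of the unmarked children of $u_0,\dots,u_{r-1}$ partition $C_{u_0}\setminus C_{u_r}$. They are separable by the cuts $u_0,\dots,u_{r-1}$. Make them one group, with auxiliary boxes $C_{u_0}$ and $C_{u_r}$.

Every frontier node belongs to exactly one group. Each set $A_j\setminus B_j$ is the union of the boxes of its group, so these sets are disjoint. There are at most $K+8K=k$ groups. ∎

## 6. The algorithm

### A measure that dominates the weights

**Lemma 7.** *In polynomial time one can compute a nonnegative measure $\mu$ on the pixels such that $\mu(R)\ge w(R)$ for every input rectangle $R$, and $\mu(\Omega)\le(\ell+1)\mathrm{OPT}$.*

*Proof.* Take a binary search tree on the $N$ pixel columns with $\ell+1$ levels. Assign each input rectangle to the highest node whose column it overlaps.

Two rectangles assigned to the same node overlap exactly when they share a pixel of its column. Their pixel–rectangle incidence matrix in that column is an interval matrix, and hence totally unimodular. By linear programming duality, we can compute masses on the column that give each of these rectangles mass at least its weight, with total mass equal to the maximum weight of a packing among them.

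Rectangles assigned to different nodes of one level are disjoint. Hence each level receives total mass at most $\mathrm{OPT}$. ∎

### Local grids

For boxes $H\subseteq Q$, define a grid $\Gamma(Q,H)$ as follows. Put $m=\mu(Q\setminus H)$. For each $i=1,\dots,q$, find the first pixel column of $Q$ at which the mass of $Q\setminus H$, accumulated from the left, reaches $im/q$. The $x$-coordinates of the grid are both boundaries of each of these columns, together with the $x$-coordinates of the sides of $Q$ and $H$. Define the $y$-coordinates in the same way using rows. There are at most $2q+4$ coordinates on each axis.

A *gap* is an open interval between consecutive grid coordinates on one axis. If a gap contains an integer, then the strip $\Sigma$ of pixels over that gap contains none of the chosen columns (or rows). The accumulated mass therefore reaches no new multiple of $m/q$ inside it, so
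$$\mu\bigl(\Sigma\cap(Q\setminus H)\bigr)\le \mu(Q\setminus H)/q. \tag{2}$$

A *frame* of the grid is a connected component of a set $A\setminus B$, where $B\subseteq A$ are boxes with coordinates on the grid and $B$ may be empty. Each set $A\setminus B$ has at most two components. Hence a grid has $q^{O(1)}$ frames.

### The dynamic program

For each box $Q$, let $V_0(Q)$ be the largest weight of an input rectangle inside $Q$, or $0$ if there is none. For $t=0,\dots,2N-1$, define
$$G_t(U)=\max\Bigl\{\sum_{C\in\mathcal C}V_t(C):\ \mathcal C\text{ is a separable family of boxes inside }U\Bigr\},$$
$$V_{t+1}(Q)=\max_{H\subseteq Q}\ \max\Bigl\{\sum_{U\in\mathcal U}G_t(U):\ \mathcal U\text{ is a set of at most }2k\text{ disjoint frames of }\Gamma(Q,H)\Bigr\},$$
where $H$ ranges over boxes.

By induction, $V_t(Q)$ is the weight of a packing of input rectangles inside $Q$, which we store with the value. The algorithm outputs the packing of weight
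$$\mathrm{ALG}=V_{2N}(\Omega).$$

Since $Q$ is itself a frame, $V_{t+1}(Q)\ge G_t(Q)\ge V_t(Q)$. In particular, $\mathrm{ALG}\ge G_0(\Omega)$, so
$$\mathrm{ALG}\ge w(S)\quad\text{for every separable packing }S\text{ of input rectangles.} \tag{3}$$

**Running time.** There are $O(N^9)$ triples $(t,Q,H)$. For each, the values $G_t(U)$ of all frames are computed in polynomial time as in Section 2. They are weights of packings, and hence polynomially bounded integers. Corollary 3 then finds the best set $\mathcal U$ in time
$$q^{O(\sqrt k)}\,n^{O(1)}=2^{O(\sqrt{\log n}\,\log\log n)}\,n^{O(1)}=n^{O(1)}.$$

## 7. Rounding a hierarchy to the local grids

**Lemma 8.** *If a packing $P'$ of input rectangles has a $k$-hierarchy with root box $\Omega$ and height at most $2N$, then*
$$\mathrm{ALG}\ \ge\ \frac{w(P')}{16}-\frac{8k(2\ell+1)}{q}\,\mu(\Omega).$$

*Proof.* We deform the boxes of the hierarchy. The input rectangles never move.

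**Monotone maps.** Let $\varphi,\psi:\{0,\dots,N\}\to\{0,\dots,N\}$ be nondecreasing maps fixing $0$ and $N$. They act on boxes by
$$[a,b]\times[c,d]\ \mapsto\ [\varphi(a),\varphi(b)]\times[\psi(c),\psi(d)],$$
where an image of zero area counts as empty.

For $1\le i\le N$, let $\pi(i)$ be the least $j$ with $\varphi(j)\ge i$. Then $\varphi(a)<i\le\varphi(b)$ if and only if $a<\pi(i)\le b$. The same holds for $\psi$. Thus the action on boxes takes preimages under a fixed map on pixels, so it preserves inclusions, disjointness and differences. It also preserves separability once empty images are discarded: replace a separating line $x=s$ by $x=\varphi(s)$, and likewise for horizontal lines.

**The rounding process.** Process the internal nodes from the root down. When $v$ is processed, its current box $Q=Q_v$ is final. Let $z$ be a pixel of $Q$ containing its centre. Let $H=H_v$ be the child box containing $z$, or $z$ itself if there is no such child.

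*Select* every gap of $\Gamma(Q,H)$ that contains a side coordinate of an auxiliary box of $v$. At most $8k$ gaps are selected, and each contains an integer. For each selected gap, choose one of its two endpoints by an independent fair coin. Let $\varphi$ map the integers in each selected $x$-gap to its chosen endpoint and fix all other integers. Define $\psi$ in the same way for the $y$-gaps. Then do the following.

1. Apply $(\varphi,\psi)$ to the auxiliary boxes of $v$.
2. For each child $u$, with current box $[a,b]\times[c,d]$, let $\varphi_u$ agree with $\varphi$ on the gaps containing $a$ or $b$, and be the identity elsewhere. Define $\psi_u$ in the same way using $c$ and $d$. Apply $(\varphi_u,\psi_u)$ to all boxes in the subtree of $u$, including auxiliary boxes.
3. Remove all nodes whose boxes have become empty.

All these maps are nondecreasing and fix $Q$ and $H$. On the box of $u$, the pair $(\varphi_u,\psi_u)$ agrees with $(\varphi,\psi)$. Hence (H1) and (H2) are preserved, both at $v$ and inside each child's subtree. The auxiliary boxes of $v$ now lie on $\Gamma(Q,H)$. Neither they nor the boxes of the children of $v$ change again.

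Call $R\in P'$ *retained* if, at the end, its leaf still exists and the leaf's box contains $R$.

**The algorithm collects the retained weight.** We claim that if $v$ has height at most $t$ in the final tree, then $V_t(Q_v)$ is at least the retained weight in its subtree. For a leaf this follows from $V_t\ge V_0$.

For an internal node, the components of its sets $A_j\setminus B_j$ are at most $2k$ disjoint frames of $\Gamma(Q_v,H_v)$. Each child box lies in one of these frames. The child boxes in one frame belong to one group, so they are separable. The claim follows by induction from the recurrence. Thus, in every outcome, $\mathrm{ALG}$ is at least the total retained weight.

**A bound on the total mass.** A child box of $v$ other than $H_v$ is disjoint from $H_v$ both before and after the rounding. It therefore avoids the central pixel, and so has at most half the area of $Q_v$.

Fix a pixel. The processed nodes $v$ for which it lies in $Q_v\setminus H_v$ all lie on one downward path, and the area at least halves from each of them to the next. Since $\Omega$ has area $2^{2\ell}$, there are at most $2\ell+1$ such nodes. Hence, in every outcome,
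$$\sum_v\mu(Q_v\setminus H_v)\le(2\ell+1)\,\mu(\Omega). \tag{4}$$

**Two ways to lose a rectangle.** Let $L(R)$ denote the current box of the leaf of $R$. Initially, every $R\in P'$ is *live*. When a proper ancestor $v$ of its leaf is processed, a live $R$ can cease to be live in two ways.

- Before the coins are tossed, $R$ is *trapped* if its leaf lies in the subtree of a child whose box is not $H_v$, and some selected gap contains both $x$-coordinates or both $y$-coordinates of $L(R)$.
- If it is not trapped, $R$ *fails* if some side of $L(R)$ moves inward in this step.

A live rectangle always lies in $L(R)$. So rectangles that remain live to the end are retained.

A rectangle trapped at $v$ lies in $Q_v\setminus H_v$ and in the strip over a selected gap. The members of $P'$ are disjoint and satisfy $w(R)\le\mu(R)$. By (2), the weight trapped at $v$ is at most $8k\,\mu(Q_v\setminus H_v)/q$. By (4), the total trapped weight is always at most
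$$8k(2\ell+1)\,\mu(\Omega)/q. \tag{5}$$

**Each side moves at most once.** Suppose $R$ is live and is not trapped at $v$, and the left side of $L(R)$ moves when $v$ is processed. Let $u$ be the child of $v$ whose subtree contains the leaf, and let $[a,b]\times[c,d]$ be its box before the move. This box is not $H_v$, since otherwise $\varphi_u$ would be the identity.

The left coordinate of $L(R)$ lies in a selected gap containing $a$ or $b$. If that gap contained $b$, it would contain both $x$-coordinates of $L(R)$, and $R$ would be trapped. So it contains $a$.

After the move, therefore, $L(R)$ and the box of $u$ have the same left coordinate. By nesting, so do all boxes on the path between them. Whenever a node on this path is processed later, that coordinate is a side of the node's own box. It thus lies on the node's grid and does not move. The same argument applies to the other three sides.

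**The probability of failure.** At each step, the set of sides of $L(R)$ that will move is determined before the coins are tossed. If $R$ is live and not trapped, these sides lie in distinct gaps. So if $j$ sides move, they all move outward with conditional probability $2^{-j}$.

By backward induction over the steps, a live rectangle with $s$ sides that have not yet moved has conditional probability at least $2^{-s}$ of never failing. In particular, each $R\in P'$ never fails with probability at least $1/16$.

A rectangle that never fails is trapped or retained. Hence the expected retained weight is at least $w(P')/16$ minus the quantity (5). Since $\mathrm{ALG}$ is at least the retained weight in every outcome, the lemma follows. ∎

## 8. Proof of Theorem 1

The algorithm of Section 6 is deterministic and runs in polynomial time. By Lemma 5 and (3),
$$w(P^{\rm ver})+w(P^{\rm hor})\le\frac{27}{2}\,\mathrm{ALG}+\frac{729\,\ell}{K}\,\mathrm{OPT}.$$
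By Lemmas 6, 7 and 8,
$$w(P^{\rm lead})\le 80\,\mathrm{ALG}+\frac{640\,k(2\ell+1)(\ell+1)}{q}\,\mathrm{OPT}.$$
Adding these inequalities and substituting the values of $K$ and $q$ gives
$$\mathrm{OPT}\le 93.5\,\mathrm{ALG}+\frac{1369}{10^6}\,\mathrm{OPT}.$$
Thus $\mathrm{ALG}\ge0.998\,\mathrm{OPT}/93.5$. The initial rounding of the weights costs at most a further factor of $0.999$. For the original weights, the approximation ratio is therefore at most
$$\frac{93.5}{0.998\cdot0.999}<94. \qquad ∎$$
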